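\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DontPrintSemicolon
\SetKwProg{Procedure}{Procedure}{}{}
\SetFuncSty{textsc}
\SetKwFunction{Phase}{Phase}

\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Reach}{\operatorname{Reach}}
\newcommand{\est}{\operatorname{est}}
\newcommand{\mincut}{\operatorname{mincut}}

\title{A $2^{\Omega(\sqrt{\log n})}$ Lower Bound for Fully Dynamic Hub Labelings,\\ Tree Covers, and Tree Cut Sparsifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known fully dynamic algorithms that approximate a general graph by trees, or by a hierarchy of hub labels, lose a superpolylogarithmic factor in the approximation or in the update time.
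We prove, without any hardness assumption, that this loss is necessary.

Our main result concerns data structures that estimate the distance between two vertices through a common hub, which both vertices find by following pointers.
Suppose that every vertex reaches at most $R\ge\log n$ records and that an update redirects $R$ records on average.
We show that the stretch must then be $2^{\Omega(\log n/\log R)}$.
This holds on sparse unweighted graphs, against an oblivious adversary, and with unlimited computation.
For $R=n^{\epsilon}$ the stretch is exponential in $1/\epsilon$, while stretch $O(1/\epsilon)$ is possible in the static setting.
It follows that every fully dynamic tree cover or probabilistic tree embedding has stretch or update time $2^{\Omega(\sqrt{\log n})}$.
This matches the trade-off of Forster, Goranci, and Henzinger [SODA '21] up to lower-order factors in the exponent.

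A second construction gives the same bound for cuts: every fully dynamic tree cut sparsifier for capacitated graphs has quality or update time $2^{\Omega(\sqrt{\log n})}$.
Both proofs reveal a graph in batches of decreasing size and show that each batch forces the error to grow by another constant factor.
\end{abstract}

\section{Introduction}

Many distance and cut problems are solved by replacing the input graph with a few trees, or with a short label for every vertex.
In the static setting, the price of doing so is small.
Distances embed into a random tree with expected stretch $O(\log n)$~\cite{Bartal96,FRT04}, and cuts are approximated within $O(\log n)$ by a distribution over trees~\cite{Racke08}.
Labels consisting of $\tilde O(n^{1/k})$ hubs give stretch $2k-1$~\cite{TZ05}.

For graphs undergoing edge insertions and deletions, the known price is much higher.
Forster, Goranci, and Henzinger~\cite{FGH21} maintain a probabilistic tree embedding with expected stretch $(\log n)^{O(i)}$ in time $m^{1/i+o(1)}(\log n)^{O(i)}$ per update, for polynomially bounded weights.
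Forster, Goranci, Nazari, and Skarlatos~\cite{FGNS23} compose hub labelings into a distance oracle with stretch $(1/\epsilon)^{O(1/\epsilon)}$ and update time $\tilde O(n^\epsilon)$.
Tree cut sparsifiers can be maintained with quality and update time $n^{o(1)}$~\cite{GRST21,BCK24}.
These algorithms stack several levels, each rebuilt more often than the one below it, and the errors of the levels multiply.
Adding levels lowers the update time and raises the error, and no choice makes both polylogarithmic.
The basic question left by this line of work is whether a better method could avoid the multiplication.

We show that it cannot be avoided.
We count only the changes that an algorithm makes to the maintained structure, its \emph{recourse}, which is a lower bound on its update time.

(1) Our main result is about \emph{hub schemes}.
A hub scheme keeps records connected by pointers, and it estimates the distance between $u$ and $v$ through a record that both of them reach.
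Redirecting one pointer can change the hubs of many vertices at once, so the labels need not be stored explicitly.
We prove that if every vertex reaches at most $R\ge \log n$ records and the amortized recourse is at most $R$, then the stretch is at least
\[
\tfrac14\cdot 2^{\log n/(100\log R)}
\]
(Theorem~\ref{thm:hub}).
For $R=n^\epsilon$ this is $2^{\Omega(1/\epsilon)}$, an exponential separation from static labels.

(2) Any small family of dynamic forests can be turned into a hub scheme.
Hence tree covers and probabilistic tree embeddings with polylogarithmic update time have stretch $n^{\Omega(1/\log\log n)}$, and one of the two parameters is always $2^{\Omega(\sqrt{\log n})}$ (Corollary~\ref{cor:trees}).
Together with~\cite{FGH21,LN22}, this determines the best simultaneous bound on stretch and update time to be $2^{(\log n)^{1/2+o(1)}}$.

(3) For cuts, we consider families of at most $R$ forests in which some edge induces a $q$-approximate minimum $s$-$t$ cut.
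We prove that recourse $R$ forces $q\ge 2^{\Omega(\min\{\sqrt{\log n},\,\log n/\log R\})}$, up to a constant factor (Theorem~\ref{thm:cut}).
In particular, capacitated graphs admit no fully dynamic tree cut sparsifier or tree flow sparsifier with polylogarithmic quality and update time.

These bounds apply to the structures just named, and they are not cell-probe lower bounds.
They do not cover oracles that derive their answers from memory by arbitrary computations, or trees that have low stretch only on average over the edges.
The bound for cuts uses the two capacities $1$ and $n$.

\paragraph{Technical contribution.}
The proof for hub schemes has three steps.

(1) We build the graph in $k$ levels.
A block of one level is made of $R^{O(1)}$ blocks of the level below, which are joined by random stars at a few vertices called ports.
We choose the ports so that the distance between two ports of a block doubles with each level.
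Even so, every port of level $j$ has many vertices within distance $j+1$.
A scheme with small stretch must therefore give each top-level port a hub of its own that is reached by a noticeable fraction of these nearby vertices.

(2) We show that far too few such hubs exist.
For each record we take the largest fraction of any one port's nearby vertices that reaches it, and we sum these fractions over the records, ignoring very small values.
After discarding a few exceptions, this sum is $O(R^2)$ per block, while a block has $R^7$ ports.
The point is that the bound does not deteriorate from level to level.
After a batch of insertions, the set of vertices that reach a record is contained in a union of old sets.
The old sets were fixed before the stars were drawn, and a sampling lemma shows that no union of them can be concentrated on the new stars.

(3) Small batches are inserted and deleted more often than large ones, in such a way that every level accounts for the same number of updates.
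An amortized algorithm then cannot save up changes for any one level.

For cuts we keep step (3) and use a gadget in which the best side of each vertex is the majority of three neighbors.
A forest groups these vertices before the neighbors' sides are revealed, and moving whole groups costs a constant factor.
Replacing each edge of the gadget by a smaller gadget makes these factors multiply.

\subsection*{Related Work}

Further fully dynamic distance oracles with small update time appear in~\cite{CGH20,CZ23,KMP24,HLS24}.
Dynamic spanning trees of low average stretch were studied in~\cite{FG19,CZ20}, and dynamic hierarchies of $j$-trees for cut problems in~\cite{GHK26}.
Polylogarithmic stretch and amortized update time are achievable for distance oracles if edges are only inserted~\cite{FNP23}.

The lower bounds that we know from the literature are all consistent with polylogarithmic stretch and update time.
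Under fine-grained hypotheses, stretch $\alpha$ requires time $m^{\Omega(1/\alpha)}$~\cite{ABKZ22}, which is vacuous for $\alpha=\log n$.
Cell-probe bounds for dynamic problems~\cite{PD06,Larsen12} are only polylogarithmic.
Lower bounds for online embeddings~\cite{BFU20,CH26} concern points that arrive in a fixed metric, with restrictions on revising the embedding instead of a budget of changes.

We borrow several ideas.
Batches of geometrically decreasing size go back to the chronogram method of Fredman and Saks~\cite{FS89}.
One level of our first construction resembles P\u{a}tra\c{s}cu's multiphase problem~\cite{Patrascu10}.
Recursive edge replacement is a standard tool for embedding lower bounds~\cite{GNRS04}.
Vertices that are attached only to terminals, and that lose when merged, underlie the lower bounds of Chen and Tan~\cite{CT24} for static contraction-based cut sparsifiers.

\section{Preliminaries}

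\paragraph{Basic Terminology.}
Graphs are undirected and have $n$ vertices, where $n$ is sufficiently large.
We write $d_G(u,v)$ for distances, $\log$ for the binary logarithm, and $x_+$ for $\max\{x,0\}$.
For a function $\varphi$ and a set $X$, let $\varphi(X)=\sum_{x\in X}\varphi(x)$.

\paragraph{Dynamic Algorithms.}
An algorithm starts from the empty graph and processes edge insertions and deletions online.
The adversary is oblivious, meaning that the updates are independent of the algorithm's random bits.
The algorithm has \emph{recourse} $R$ if, on every sequence of $T$ updates, it makes at most $RT+f(n)$ changes in expectation, for some function $f$.
For a forest, a change is the insertion or removal of an edge.
Modifying lengths or capacities is free.
Forests may have auxiliary nodes, up to $n^{O(1)}$ of them.

\paragraph{Dynamic Hub Schemes.}
A \emph{hub scheme} maintains a directed graph $H$.
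Its nodes are called \emph{records} and include the vertices of $G$, and its arcs are called \emph{pointers}.
Let $\Reach(u)$ be the set of records reachable from $u$ in $H$.
At every time, the scheme also specifies a number $\lambda(u,h)\in[0,\infty]$ for each vertex $u$ and each $h\in\Reach(u)$.
Its distance estimate is
\[
\est(u,v)=\min\{\lambda(u,h)+\lambda(v,h) : h\in\Reach(u)\cap\Reach(v)\}.
\]
We require that $\est(u,v)\ge d_G(u,v)$ always holds.
The scheme has \emph{stretch} $\alpha$ if, for every fixed update sequence, time, and pair $u\ne v$, we have $\est(u,v)\le\alpha\, d_G(u,v)$ with probability at least $1/2$.
It has \emph{width} $R$ if always $|\Reach(u)|\le R$.
A change is any modification of the set of pointers leaving one record, where a record that does not exist has no pointers.
The numbers $\lambda(u,h)$ are free: they may depend on the entire graph and need not be stored.

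\paragraph{Dynamic Tree Covers and Tree Embeddings.}
A weighted forest $T$ \emph{dominates} $G$ if it contains the vertices of $G$ and $d_T(u,v)\ge d_G(u,v)$ for all $u,v$.
A \emph{tree cover} with stretch $\alpha$ is a family of dominating forests such that, for every fixed update sequence, time, and pair, with probability at least $1/2$ some forest $T$ has $d_T(u,v)\le \alpha\,d_G(u,v)$.
A \emph{probabilistic tree embedding} with stretch $\alpha$ is a single dominating forest with $\Ex[d_T(u,v)]\le\alpha\,d_G(u,v)$.
As in~\cite{FGH21}, the algorithm reports all changes to the forests, so its update time is at least its recourse.

\paragraph{Dynamic Cut Forests.}
A \emph{cut forest} of a capacitated graph $G$ is a forest containing the vertices of $G$, in which two vertices lie in the same tree if and only if they are connected in $G$.
A forest edge \emph{induces} the cut between the vertices on one side of it and all other vertices.
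A family of cut forests has \emph{quality} $q$ if the following holds for every fixed update sequence, time, and connected pair $s,t$: with probability at least $1/2$, some edge of some forest induces an $s$-$t$ cut of capacity at most $q\cdot\mincut_G(s,t)$.

\paragraph{Nested Batches.}
A \emph{batch process} consists of a graph $G_0$ and a randomized rule for producing \emph{batches} $E_1,\dots,E_\kappa$ of new edges.
The rule draws $E_j$ depending on the earlier batches, and we set $G_j=G_{j-1}+E_j$.
The sizes $m_j=|E_j|$ are fixed, and $m_{j+1}$ divides $m_j$.

\begin{lemma}\label{lem:schedule}
For every batch process and every algorithm with recourse $R\geq 1$, there are a random update sequence and random times $\tau_0\le\dots\le\tau_\kappa$, independent of the algorithm's random bits, with the following properties.
Call the \emph{history at $\tau_j$} the algorithm's random bits, the times $\tau_0,\dots,\tau_\kappa$, and all choices of the adversary up to time $\tau_j$.
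\begin{enumerate}
\item[(a)] The graph at time $\tau_j$ is $G_j$.
\item[(b)] Conditioned on the history at $\tau_{j-1}$, the batch $E_j$ is distributed according to the rule.
\item[(c)] The expected number of changes between $\tau_{j-1}$ and $\tau_\kappa$ is at most $3\kappa R\,m_j$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[ht]
\caption{The Update Sequence}\label{alg:phase}
\Procedure{\Phase{$j$}}{
 Draw a batch $E_j$ with fresh randomness and insert its edges\;
 \lIf{$j<\kappa$}{call \Phase{$j+1$} exactly $m_j/m_{j+1}$ times}
 Delete the edges of $E_j$\;
}
\end{algorithm}

\begin{proof}
Insert the edges of $G_0$ and call \Phase{$1$} of Algorithm~\ref{alg:phase} a total of $Q$ times.
There are $Qm_1/m_j$ calls of level $j$, so the calls perform $2\kappa Qm_1$ updates.
For large enough $Q$, the expected total number of changes is at most $3\kappa RQm_1$.

Choose a call of level $\kappa$ uniformly at random.
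For each $j$, the call of level $j$ that encloses it is uniform among the calls of that level.
Let $\tau_{j-1}$ be the time at which this enclosing call starts, and let $\tau_\kappa$ be the time at which $E_\kappa$ has been inserted.
Properties (a) and (b) hold by construction.
The interval from $\tau_{j-1}$ to $\tau_\kappa$ lies inside the enclosing call of level $j$, and calls of one level are disjoint in time.
Dividing $3\kappa RQm_1$ by their number gives (c).
\end{proof}

\section{Lower Bound for Hub Schemes}\label{sec:hub}

We first analyze a random assignment of items to heads.
We then use it to build a hierarchy of blocks, and finally we bound how well a hub scheme can adapt to this hierarchy.
Throughout the section, $R\ge\log n$ is an integer and
\[
\eta=R^{-8},\qquad Y=R^{7},\qquad D=R^{20},\qquad M=DY^2,\qquad B=D^2Y=R^{47}.
\]
Note that $BY=MD$.
Let $k$ be the largest integer with $3YB^k\le n$.
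Until Theorem~\ref{thm:hub} we assume $k\ge1$.
Then $k\le R$ and $R^{47}\le n$.

\subsection{Analysis of a Random Assignment Process}

Consider a set $P$ of items that is divided into blocks.
Each block has $MD$ items and $M$ \emph{heads}, and there are at most $n$ heads in total.
Independently in each block, the items are distributed uniformly at random among the heads so that every head receives $D$ of them.
Let $N(S)$ be the set of items received by a set $S$ of heads.
For a function $\varphi$ on $P$ and a head $t$, let $\bar\varphi(t)$ be the average of $\varphi$ over the items in the block of $t$.

The next lemma says that a sum of functions, each fixed in advance, cannot put much mass on heads where it is far above its average.
This holds even if the summands are selected after the assignment is known.

\begin{lemma}\label{lem:sampling}
Let $\mathcal F$ be a fixed finite family of functions $\varphi:P\to[0,c_\varphi]$ with $\sum_{\varphi\in\mathcal F}\varphi(p)\le R$ for every item $p$.
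With probability at least $1-2/n^2$, the following holds for every subfamily $\mathcal F'\subseteq\mathcal F$.
If $F=\sum_{\varphi\in\mathcal F'}\varphi$ and $c=\sum_{\varphi\in\mathcal F'}c_\varphi$, then the set
\[
S_F=\bigl\{t : F(N(t))>D\,(\eta+4\bar F(t))\bigr\}
\]
satisfies $F(N(S_F))\le 2Rc$.
\end{lemma}

\begin{proof}
We may ignore functions with $c_\varphi=0$.
Fix a non-empty set $S$ of heads.
Let $\mu_\varphi=\Ex[\varphi(N(S))]=D\sum_{t\in S}\bar\varphi(t)$ and
\[
\Phi_S=\sum_{\varphi\in\mathcal F}\bigl(\varphi(N(S))-2\mu_\varphi-Rc_\varphi\bigr)_+ .
\]

We first bound the expectation of $\Phi_S$.
Fix $\varphi$, drop the subscripts, and let $X=\varphi(N(S))$.
In each block, $N(S)$ is a sample without replacement.
The expectation of a convex function of the sum of such a sample is at most its value for sampling with replacement~\cite[Theorem~4]{Hoeffding63}.
The blocks are independent and $e^y\le 1+2y$ on $[0,1]$, so $\Ex[e^{X/c}]\le e^{2\mu/c}$.
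For all $x,\theta\ge0$ we have $(x-\theta)_+\le c\,e^{-\theta/c}(e^{x/c}-1)$.
Taking $\theta=2\mu+Rc$ gives
\[
\Ex[(X-2\mu-Rc)_+]\le c\,e^{-R}\bigl(1-e^{-2\mu/c}\bigr)\le 2\mu\,e^{-R}.
\]
Since $\sum_\varphi\mu_\varphi\le RD|S|$, we obtain $\Ex[\Phi_S]\le 2Re^{-R}D|S|\le \eta D|S|/4$.

Next, expose the $D|S|$ items of $N(S)$ one at a time.
Exchanging one item of $N(S)$ for another changes $\Phi_S$ by at most $R$.
Two possible outcomes of an exposure step can be coupled, by transposing the two items, so that the final sets differ by at most one exchange.
The Doob martingale therefore has differences at most $R$, and Azuma's inequality~\cite{McDiarmid89} gives
\[
\Pr[\Phi_S>\eta D|S|/2]\le\exp\Bigl(-\frac{\eta^2D|S|}{32R^2}\Bigr)=\exp\Bigl(-\frac{R^2|S|}{32}\Bigr)\le n^{-3|S|}.
\]
By a union bound, with probability at least $1-2/n^2$ we have $\Phi_S\le\eta D|S|/2$ for all $S$.

Assume this event, fix a subfamily, and let $S=S_F$. Then
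\[
F(N(S))\le 2D\sum_{t\in S}\bar F(t)+Rc+\frac{\eta D|S|}{2}\le \frac{F(N(S))}{2}+Rc ,
\]
where the second inequality uses the definition of $S_F$.
\end{proof}

\subsection{A Hierarchy of Blocks}

We now define a batch process with $\kappa=k$.
The graph $G_j$ consists of $B^{k-j}$ \emph{blocks} of level $j$, with no edges between them, and of isolated vertices.
Some vertices of each block are its \emph{heads}, and the heads are partitioned into \emph{classes} of size $Y$.

A block of level $0$ is a star with $Y$ leaves.
Its center is called a \emph{source}.
Its leaves are its heads, and they form a single class.
For $j\ge1$, the batch $E_j$ is drawn as follows.
\begin{enumerate}
\item In each block of level $j-1$, choose a class uniformly at random. Its heads are the \emph{ports} of that block.
\item Divide the blocks of level $j-1$ into fixed groups of $B$. Each group, together with $M$ isolated vertices as its heads, becomes a block of level $j$.
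\item In each new block, distribute the $BY=MD$ ports uniformly at random among the heads, $D$ to each. Join every port to its head by an edge.
\end{enumerate}
It remains to define the new classes.
Say that two heads \emph{conflict} if they have ports in a common block of level $j-1$.
A head conflicts with fewer than $DY$ others.
By the theorem of Hajnal and Szemer\'edi~\cite{HS70}, a graph of maximum degree less than $r$ has a proper $r$-coloring whose color classes differ in size by at most one.
With $r=DY$, this partitions the $M=DY^2$ heads of a block into conflict-free classes of size $Y$.

The batch sizes are $m_j=YB^{k-j+1}$.
The construction uses at most $3YB^k\le n$ vertices and at most as many edges.
All edges have length $1$.

\begin{lemma}\label{lem:far}
Two heads of the same class in a block of level $j$ are at distance at least $2^{j+1}$ in $G_j$.
\end{lemma}

\begin{proof}
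This is clear for $j=0$.
For $j\ge1$, consider a simple path between the two heads.
Only ports have edges leaving a block of level $j-1$, and each port has exactly one such edge.
So whenever the path enters such a block, it leaves through a different port.
By induction it spends at least $2^j$ edges inside.
The two heads do not conflict, so this happens at least twice.
\end{proof}

A \emph{route} of a head of level $0$ is the edge to its source.
A route of a head $t$ of level $j\ge1$ consists of an edge from $t$ to one of its ports, followed by a route of that port.
Thus every head of level $j$ has exactly $D^j$ routes.
Each has length $j+1$ and ends at a source, and different routes may end at the same source.

\subsection{Bounding the Concentration of Records}

Fix a hub scheme with width $R$ and recourse $R$, and apply Lemma~\ref{lem:schedule}.
Let $H_j$ be the pointer graph at time $\tau_j$.
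A route of level $j$ \emph{sees} a record $h$ if its source reaches $h$ in $H_j$.
We will declare some routes \emph{good}.
For a record $h$ and a head $t$ of level $j$, define
\[
w^{(j)}_h(t)=\frac{\text{number of good routes of $t$ that see $h$}}{D^j},
\qquad
a^{(j)}_h=\max_t\bigl(w^{(j)}_h(t)-j\eta\bigr)_+ ,
\]
where the maximum ranges over all heads of level $j$ in all blocks.

\begin{lemma}\label{lem:invariant}
For $0\le j\le k$, the good routes of level $j$ can be chosen, as a function of the history at $\tau_j$, so that
\begin{enumerate}
\item[(i)] $\sum_h a^{(j)}_h\le 4R^2B^{k-j}$ always holds, and
\item[(ii)] the expected fraction of routes of level $j$ that are not good is at most $15j/R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$, declare all routes good.
The $B^k$ sources reach at most $RB^k$ records, and each of these has $a^{(0)}_h\le1$.

Let $j\ge1$ and $\delta=(j-1)\eta$.
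Call a route of level $j$ a \emph{candidate} if the route of level $j-1$ that it extends is good.
Given the history at $\tau_{j-1}$, all heads of level $j-1$ are equally likely to become ports, and all have equally many routes.
So the expected fraction of non-candidates is at most $15(j-1)/R^2$.

\underline{Step 1: The old records.}
Condition on the history at $\tau_{j-1}$ and on the set $P$ of ports.
For each record $z$, split the restriction of $w_z^{(j-1)}$ to $P$ into the two functions
\[
\ell_z=\min\{w^{(j-1)}_z,\delta\}\le\delta
\qquad\text{and}\qquad
g_z=(w^{(j-1)}_z-\delta)_+\le a^{(j-1)}_z .
\]
Let $\mathcal F$ consist of all these functions, with the stated upper bounds as the numbers $c_\varphi$.
A route sees at most $R$ records, so the functions sum to at most $R$ at every port.
They are fixed before the ports are distributed among the heads, so Lemma~\ref{lem:sampling} applies.
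If its conclusion fails, we declare no route good, and (i) is trivial.
This has probability at most $2/n^2\le 1/R^2$.
From now on assume that the conclusion holds.

\underline{Step 2: The new records.}
Let $Z$ be the set of records whose outgoing pointers differ between $H_{j-1}$ and $H_j$.
By Lemma~\ref{lem:schedule}(c), $\Ex|Z|\le3kRm_j\le 3R^2m_j$.
For a record $h$, let $X(h)$ consist of $h$ and of all $z\in Z$ such that, in $H_j$, some vertex reaches $z$ and $z$ reaches $h$.
These sets have two properties.
\begin{itemize}
\item If a source reaches $h$ in $H_j$, then it reaches some record of $X(h)$ in $H_{j-1}$.
Indeed, follow a path to $h$ in $H_j$ until the first record in $Z$, or until $h$ if there is none. All pointers used also exist in $H_{j-1}$.
\item Every record $z$ belongs to $X(h)$ for at most $R$ records $h$.
If some vertex reaches $z$ in $H_j$, then all these $h$ are reached by that vertex. Otherwise $h=z$.
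\end{itemize}
Define a sum of members of $\mathcal F$, and the corresponding sum of upper bounds, by
\[
F_h=\sum_{z\in X(h)}g_z+\sum_{z\in X(h)\cap Z}\ell_z,
\qquad
c_h=\sum_{z\in X(h)}a^{(j-1)}_z+\delta\,|X(h)\cap Z| .
\]
The only record of $X(h)$ that can lie outside $Z$ is $h$ itself.
By the first property, every head $t$ of level $j$ therefore satisfies
\begin{equation}\label{eq:weight}
\frac{\text{number of candidates of $t$ that see $h$}}{D^{j-1}}\le D\delta+F_h(N(t)).
\end{equation}
By the second property and the induction hypothesis,
\begin{equation}\label{eq:sums}
\sum_hF_h(p)\le R^2\ \text{ for every port $p$},
\qquad
\sum_hc_h\le R\bigl(4R^2B^{k-j+1}+\delta|Z|\bigr).
\end{equation}

\underline{Step 3: The good routes.}
For every record $h$ and every head $t\in S_{F_h}$, discard all candidates of $t$ that see $h$.
The remaining candidates are good.

We verify (i).
If $t\in S_{F_h}$, then $w^{(j)}_h(t)=0$.
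Otherwise \eqref{eq:weight} gives $w_h^{(j)}(t)\le j\eta+4\bar F_h(t)$.
Hence $a_h^{(j)}$ is at most four times the sum, over the $B^{k-j}$ blocks, of the average of $F_h$ on the ports of that block.
Summing over $h$ and using \eqref{eq:sums} gives (i).

We verify (ii).
For $t\in S_{F_h}$ we have $F_h(N(t))>D\eta$, so the right-hand side of \eqref{eq:weight} is at most $jF_h(N(t))\le RF_h(N(t))$.
By Lemma~\ref{lem:sampling}, at most $D^{j-1}\cdot 2R^2\sum_hc_h$ candidates are discarded.
There are $D^{j-1}m_j$ routes of level $j$, where $m_j=YB^{k-j+1}$.
Using \eqref{eq:sums} and $\delta\le R\eta$, the expected fraction discarded is at most
\[
\frac{8R^5}{Y}+\frac{2R^4\eta\,\Ex|Z|}{m_j}\le\frac{8}{R^2}+\frac{6}{R^2}.
\]
Adding the non-candidates and the failure probability from Step~1 gives (ii).
\end{proof}

\begin{theorem}\label{thm:hub}
Let $R\ge\log n$ be an integer.
Every fully dynamic hub scheme with width $R$ and recourse $R$ has stretch
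\[
\alpha\ge\tfrac14\cdot2^{\log n/(100\log R)} .
\]
This holds already for unweighted graphs with at most $n$ edges.
\end{theorem}

\begin{proof}
The choice of $k$ gives $k\ge\log n/(47\log R)-2$.
If $k<1$, the claimed bound is below $1$, so assume $k\ge1$.
We show that $\alpha\ge2^k/(k+1)$.
This suffices because $2^k/(k+1)\ge2^{k/2-1}$.

Suppose that $\alpha<2^k/(k+1)$, and consider time $\tau_k$, when there is a single block.
Call a route from a head $t$ to a source $u$ \emph{served} if $\est(u,t)\le\alpha(k+1)$.
The routes do not depend on the scheme's random bits and have length $k+1$, so each is served with probability at least $1/2$.
By Lemma~\ref{lem:invariant}(ii), the expected fraction of routes that are both served and good is at least $1/2-15/R\ge1/4$.

Let $p_t$ be the fraction of the routes of $t$ that are served and good.
Fix an outcome and a class $\Pi$ with $\sum_{t\in\Pi}p_t\ge Y/4$.
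Each served route of $t$ sees a record $h\in\Reach(t)$ with $\lambda(t,h)\le\alpha(k+1)$.
Since $|\Reach(t)|\le R$, every $t\in\Pi$ with $p_t>0$ has such a record $h_t$ with $w^{(k)}_{h_t}(t)\ge p_t/R$.

These records are distinct.
If $h_t=h_{t'}$ for $t\ne t'$, then $\est(t,t')\le2\alpha(k+1)<2^{k+1}$, which by Lemma~\ref{lem:far} underestimates the distance.
Therefore
\[
\sum_ha^{(k)}_h\ge\frac{Y}{4R}-Yk\eta\ge\frac{R^6}{4}-1>4R^2,
\]
contradicting Lemma~\ref{lem:invariant}(i).
\end{proof}

\section{Lower Bound for Cut Forests}\label{sec:cut}

In this section we build a graph with two terminals whose minimum cut is not approximated by any cut that a slowly changing forest induces.
Let $R\ge\log n$ be an integer.
Let $k$ be the largest integer such that $L=10\cdot4^kR^4$ satisfies $4(3L^2)^k\le n$.
Then $k\le R$ and
\begin{equation}\label{eq:k}
k+1=\Omega\bigl(\min\{\sqrt{\log n},\ \log n/\log R\}\bigr).
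\end{equation}
Until Theorem~\ref{thm:cut} we assume $k\ge1$.
An edge is \emph{heavy} if it has capacity $n$.

There are $N_j=(3L^2)^{k-j}$ \emph{gadgets} of level $j$, each with two terminals $s$ and $t$.
A gadget of level $0$ is an edge of capacity $1$, and these edges form the graph $G_0$.
A gadget of level $j\ge1$ has two new terminals, $2L$ \emph{switches} $a_1,\dots,a_L,b_1,\dots,b_L$, and $L^2$ \emph{voters} $v_{xy}$ for $1\le x,y\le L$.
It also contains $3L^2$ gadgets of level $j-1$, its \emph{children}.
The gadgets of level $j$ are assembled by two batches.
\begin{enumerate}
\item The \emph{wiring batch} links each voter $v_{xy}$ to each of $s$, $a_x$, and $b_y$ through a child of its own. Two heavy edges attach the terminals of this child to the two vertices being linked.
\item The \emph{switching batch} joins each switch by a heavy edge to $s$ or to $t$, independently and uniformly at random.
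\end{enumerate}
The two batches have sizes $2N_{j-1}$ and $2LN_j$, so consecutive sizes have ratio $3L$ or $L$.
This is a batch process with $\kappa=2k$ and with at most $4N_0\le n$ vertices and edges.

Fix an algorithm that maintains at most $R$ cut forests with total recourse $R$, and apply Lemma~\ref{lem:schedule}.
For each forest and each gadget of level $j\ge1$, we partition the voters into \emph{groups} of $100$, based on the forest just before the switching batch of level $j$.
If all voters of the gadget lie in one tree, we list them in the order of their first visits by an Euler tour of this tree and cut the list into consecutive groups.
Otherwise we group them arbitrarily.

Let $\xi_a=1$ if the switch $a$ is joined to $t$, and $\xi_a=-1$ otherwise.
For a group $P$, define
\[
X_P=\sum_{v_{xy}\in P}(\xi_{a_x}+\xi_{b_y}),
\qquad
\psi_P=\min\{100+X_P/2,\ 200-X_P/2\}\le150 .
\]
To interpret $\psi_P$, consider a cut that contains no heavy edge.
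Call a gadget \emph{split} if the cut separates its terminals.
In a split gadget, a voter $v_{xy}$ on the side of $s$ has $1+(\xi_{a_x}+\xi_{b_y})/2$ split children attached to it.
On the side of $t$ it has $2-(\xi_{a_x}+\xi_{b_y})/2$.
So a group that lies entirely on one side accounts for at least $\psi_P$ split children.

\begin{lemma}\label{lem:gadget}
With probability $1-o(1)$, every gadget of every level $j\ge1$ has the following properties.
\begin{enumerate}
\item[(a)] At least one switch is joined to $t$.
\item[(b)] At most $0.76L^2$ voters $v_{xy}$ have $\xi_{a_x}=1$ or $\xi_{b_y}=1$.
\item[(c)] For each of the forests, $\sum_P\psi_P\ge0.87L^2$, where $P$ ranges over the groups of the gadget.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the history before the switching batch.
This fixes the groups, while the signs $\xi$ remain independent and uniform.
Property (a) fails with probability $2^{-2L}$, and the count in (b) has expectation $0.75L^2$.

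For (c), write $\psi_P=100+X_P/2-(X_P-100)_+$.
Two distinct voters share at most one switch, so $\Ex[X_P^2]\le2\cdot100+100\cdot99=100\cdot101$.
The variable $X_P$ is symmetric, and $(y-100)_+\le y^2/400$ for all $y$.
Hence
\[
\Ex[(X_P-100)_+]=\tfrac12\Ex[(|X_P|-100)_+]\le\tfrac{101}{8}.
\]
It follows that $\Ex[\sum_P\psi_P]\ge0.873L^2$.

Flipping one of the $2L$ signs affects $L$ voters, so it changes each of the quantities in (b) and (c) by at most $L$.
By the bounded differences inequality~\cite{McDiarmid89}, each property fails with probability $e^{-\Omega(L)}$.
Since $L\ge R^4$, a union bound over at most $n$ gadgets and $R$ forests finishes the proof.
\end{proof}

\begin{theorem}\label{thm:cut}
There is a constant $\gamma>0$ such that the following holds for every integer $R\ge\log n$.
Every fully dynamic algorithm that maintains at most $R$ cut forests with total recourse $R$ has quality
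\[
q\ge\tfrac13\cdot2^{\gamma\min\{\sqrt{\log n},\ \log n/\log R\}} .
\]
This holds already for graphs with at most $n$ edges and capacities in $\{1,n\}$.
\end{theorem}

\begin{proof}
By \eqref{eq:k}, it suffices to prove $q\ge\frac12\cdot1.14^k$, which is trivial for $k=0$.
So let $k\ge1$.
Let $Z_j$ be the number of edges removed from the forests between the start of the switching batch of level $j$ and the final time $\tau_\kappa$.
Lemma~\ref{lem:schedule}(c) gives $\Ex[Z_j]\le12kRLN_j$.
Define
\[
\Lambda=\sum_{j=1}^k300\,(Z_j+1)\,(0.87L^2)^{j-1-k}.
\]
Then
\[
\Ex[\Lambda]\le\sum_{j=1}^k\frac{3900\,kR}{0.87L}\Bigl(\frac{3}{0.87}\Bigr)^{k-j}\le\frac{5000\,k^2R\,4^k}{L}\le\frac{500}{R}.
\]
So with probability $1-o(1)$, we have $\Lambda\le1/2$ and the conclusion of Lemma~\ref{lem:gadget} holds.
Assume both.
By property (a) and induction on the level, every completed gadget is connected.
Let $s^*$ and $t^*$ be the terminals of the single gadget of level $k$.

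\underline{Claim 1:} $\mincut(s^*,t^*)\le(0.76L^2)^k$.

In a gadget that is to be split, put each switch on the side of its terminal, and each voter on the side of the majority of the three vertices it is linked to.
A voter then has one child to be split if one of its switches is joined to $t$, and none otherwise.
Split those children recursively, and keep every other child on one side.
No heavy edge is cut, and property (b) gives the claim.

\underline{Claim 2:} At time $\tau_\kappa$, every $s^*$-$t^*$ cut induced by a forest edge has capacity at least $\frac12(0.87L^2)^k$.

Fix a forest and an edge $f$ of it that induces such a cut.
If the cut contains a heavy edge, its capacity is at least $n\ge(3L^2)^k$.
Assume that it does not.
Call a group of this forest \emph{broken} if it has voters on both sides.

Just before the switching batch of level $j$, all voters of a gadget of level $j$ are connected, and different gadgets of this level are not.
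So the voters of each gadget lie in one tree, and different gadgets have different trees.
Each group is connected by the segment of the Euler tour from its first to its last voter.
These segments are disjoint parts of the tours, so every forest edge lies on at most two of them.
A group can be broken only if its segment contains $f$ or an edge that was later removed.
Hence at most $2(Z_j+1)$ groups of level $j$ are broken.

Let $x_j$ be the number of split gadgets of level $j$, so $x_k=1$.
Each unbroken group $P$ in a split gadget accounts for at least $\psi_P$ split children.
Property (c) and $\psi_P\le150$ give
\[
x_{j-1}\ge0.87L^2\,x_j-300\,(Z_j+1).
\]
Unrolling this yields $x_0\ge(0.87L^2)^k(1-\Lambda)$.
The capacity of the cut is $x_0$, which proves Claim~2.

The two claims hold with probability $1-o(1)$, and the quality guarantee for $s^*,t^*$ holds with probability at least $1/2$.
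So for some outcome all of them hold, and $q\ge\frac12(0.87/0.76)^k\ge\frac12\cdot1.14^k$.
\end{proof}

\section{Applications}

\subsection{Dynamic Tree Covers and Tree Embeddings}

To apply Theorem~\ref{thm:hub} to forests of arbitrary depth, we use top trees.
A \emph{top tree} of a tree is a rooted binary tree whose nodes, called clusters, are subtrees.
The leaves are the single edges, and the root is the whole tree.
Every other cluster, and the root, is the union of its two children, which share exactly one vertex.
For a forest with $N$ nodes, top trees of height $O(\log N)$ can be maintained so that each edge insertion or removal creates and destroys $O(\log N)$ clusters~\cite{AHLT05}.

\begin{lemma}\label{lem:toptree}
A dynamic tree cover with at most $R$ forests, total recourse $R$, and stretch $\alpha$ yields a hub scheme with width and recourse $O(R\log n)$ and stretch $\alpha$.
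\end{lemma}

\begin{proof}
For each forest $T$, maintain top trees.
Create a record for every cluster, and a record $h_{T,x}$ without pointers for every node $x$ of $T$.
Each cluster points to its parent.
A leaf cluster also points to the records $h_{T,x}$ of both endpoints of its edge.
Any other cluster also points to $h_{T,x}$ for the node $x$ shared by its children.
Each vertex $u$ of $G$ points, in each forest where it is not isolated, to the cluster of one incident edge.
We replace this pointer only when that edge is removed.
Set $\lambda(u,h_{T,x})=d_T(u,x)$, and set $\lambda=\infty$ for all other records.

A vertex reaches $O(\log n)$ records per forest, and a change to a forest modifies $O(\log n)$ records.
Since the forests dominate $G$, distances are never underestimated.
Now let $u\ne v$ lie in the same tree of $T$.
If they point to the same leaf cluster, both reach $h_{T,u}$.
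Otherwise let $x$ be the node shared by the two children of the lowest common ancestor of their leaf clusters.
Then $x$ lies on the path from $u$ to $v$, and both vertices reach $h_{T,x}$.
In either case $\est(u,v)\le d_T(u,v)$.
\end{proof}

\begin{corollary}\label{cor:trees}
Let $R\ge\log n$ be an integer.
Every fully dynamic tree cover with at most $R$ forests, and every fully dynamic probabilistic tree embedding, with expected amortized update time at most $R$ has stretch at least $\frac18\cdot2^{\log n/(300\log R)}$ on unweighted graphs with at most $n$ edges.
In particular, for probabilistic tree embeddings the stretch or the update time is $2^{\Omega(\sqrt{\log n})}$.
For tree covers, the stretch, the update time, or the number of forests is $2^{\Omega(\sqrt{\log n})}$.
\end{corollary}

\begin{proof}
By Markov's inequality, a probabilistic tree embedding with stretch $\alpha$ is a tree cover with one forest and stretch $2\alpha$.
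Apply Lemma~\ref{lem:toptree}, and then Theorem~\ref{thm:hub} with $R^3$ in place of $R$.
For the last statements, take $R=\lceil2^{\sqrt{\log n}}\rceil$.
\end{proof}

The exponent $1/2$ is optimal.
The algorithm of~\cite{FGH21} uses a decremental $2$-approximate single-source shortest paths algorithm as a black box.
One may use that of {\L}\k{a}cki and Nazari~\cite{LN22}, whose expected amortized update time is $2^{(\log n)^{1/2+o(1)}}$.
With $i=\lceil\sqrt{\log n}\rceil$ levels, the stretch and the expected amortized update time of the embedding are then both $2^{(\log n)^{1/2+o(1)}}$ for polynomially bounded weights.

\subsection{Dynamic Tree Cut Sparsifiers}

A \emph{tree cut sparsifier} of quality $q$ is a capacitated forest $T$, containing the vertices of $G$, such that
\[
\mincut_G(A,A')\le\mincut_T(A,A')\le q\cdot\mincut_G(A,A')
\]
for all disjoint vertex sets $A,A'$.
Every tree flow sparsifier of quality $q$ is also a tree cut sparsifier of quality $q$.

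\begin{corollary}\label{cor:sparsifier}
Every fully dynamic algorithm that explicitly maintains a tree cut sparsifier of a graph with capacities in $\{1,n\}$ has quality or expected amortized update time $2^{\Omega(\sqrt{\log n})}$.
This also holds if, at each fixed time, the output is a sparsifier only with probability $1-1/n$.
\end{corollary}

\begin{proof}
After dropping the edges of capacity zero, $T$ is a cut forest.
For connected $s,t$, let $f$ be an edge of minimum capacity on their path in $T$.
Its capacity is $\mincut_T(s,t)\le q\cdot\mincut_G(s,t)$.
Applying the left inequality to the two sides of the cut induced by $f$ shows that this cut has at most the capacity of $f$ in $G$.
So $T$ has quality $q$ as a cut forest, and we apply Theorem~\ref{thm:cut} with $R=\lceil2^{\sqrt{\log n}}\rceil$.
The proof of that theorem uses the guarantees of the forest at only $k+1=O(\log n)$ times, so the failure probability is harmless.
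\end{proof}

\subsection{Dynamic Distance Oracles}

Hub schemes are closed under the composition used to bootstrap distance oracles.
If each vertex points to its hubs in one labeling, and each hub points to its own hubs in a labeling of a smaller graph, the result is again a hub scheme.
The oracle of~\cite{FGNS23} answers queries in this way, and the oracle of~\cite{FGH21} is a tree cover.
Theorem~\ref{thm:hub} with $R=\lceil n^\epsilon\rceil$ limits all such constructions.

\begin{corollary}
For every constant $\epsilon>0$, a fully dynamic hub scheme with width and recourse $n^\epsilon$ has stretch $\Omega(2^{1/(100\epsilon)})$.
\end{corollary}

Among hub schemes, the stretch $(1/\epsilon)^{O(1/\epsilon)}$ of~\cite{FGNS23} is thus optimal up to a factor $O(\log(1/\epsilon))$ in the exponent.

Finally, our constructions use deletions only to defeat amortization.

\begin{corollary}
Theorems~\ref{thm:hub} and~\ref{thm:cut} also hold for algorithms that handle only insertions and make at most $R$ changes per insertion in the worst case.
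\end{corollary}

\begin{proof}
Insert $G_0$ and then each batch once, and let $\tau_j$ be the time at which $G_j$ is complete.
The number of changes between $\tau_{j-1}$ and $\tau_\kappa$ is at most $R(m_j+\dots+m_\kappa)\le\kappa Rm_j$.
So all conclusions of Lemma~\ref{lem:schedule} hold, and the proofs use nothing else about the update sequence.
\end{proof}

\end{document}
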